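\documentclass{article}
\usepackage{amssymb,amsmath}
\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{os}[lem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\qed}{\hfill$\square$\par\medbreak}
\begin{document}

\title{Singular diffusions in domains: pathwise uniqueness and comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove pathwise uniqueness, and a comparison principle for Bellman--Isaacs
equations, for second order operators with variable coefficients which have a
Bessel type singularity, or a first order degeneracy, at the boundary. The
boundary may be attainable and may have corners, and no ellipticity is required
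along it. The results apply to
$\mathcal L=\tr(AD^2)+\frac cd\,v\cdot\nabla$ in bounded domains, where $d$ is
the distance from the boundary, in the whole Neumann range. They settle Swart's
problem in the ball and give pathwise uniqueness for interacting square root
diffusions in the orthant and for Wishart processes which hit the boundary.
\end{abstract}

\section{Introduction}

The subject of this paper is the singular operator
\begin{equation}\label{sing}
\mathcal L=\tr(AD^2)+\frac{c}{d}\,v\cdot\nabla+b\cdot\nabla
\end{equation}
in a bounded domain $\Omega$, under the condition $v\cdot\nabla u=0$ on
$\partial\Omega$, together with the degenerate operators to which it reduces.
Here $d$ is the distance from $\partial\Omega$, the field $v$ is transversal to
$\partial\Omega$, and all the coefficients are variable.

Metafune, Negro and Spina \cite{MNS} proposed this problem and solved its
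constant coefficient model in the half-space. They proved generation, maximal
regularity and domain characterization in weighted $L^p$ spaces for $c>-1$, the
normal diffusion being normalized to $1$. Related estimates are in
\cite{DoPh,Ne}. These results are of Calder\'on--Zygmund type and rest on
ellipticity.

The other classical approach to variable coefficients compares the operator at
two nearby points. It needs no ellipticity, it constructs the diffusion as a
function of the driving noise, and in the form given in \cite{CIL} it applies to
nonlinear equations. However, it needs a Lipschitz square root of the diffusion
matrix, and this fails here. Indeed the substitution $\rho=y^2$ gives
\[
D_{yy}+\frac cyD_y=4\rho D_{\rho\rho}+2(c+1)D_\rho ,
\]
so that the singular drift is traded for the square root $\sqrt\rho$. One is led
to the equation
\begin{equation}\label{sde}
dZ_t=\sigma(Z_t)\,dB_t+b(Z_t)\,dt
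\end{equation}
in a closed set, with $\sigma$ only $\frac12$-H\"older at the boundary. In
dimension one pathwise uniqueness is the theorem of Yamada and Watanabe
\cite{YW}. Their proof extends to systems in which each noise coefficient depends
only on its own coordinate, see \cite{GM}. The coupled case is harder, as three
well studied examples show.

The first is the equation in the closed unit ball
\begin{equation}\label{ball}
dZ_t=\sqrt{2(1-|Z_t|^2)}\,dB_t-\kappa Z_t\,dt ,
\end{equation}
which corresponds to $c=\kappa-1$. Swart \cite{Sw} proved pathwise uniqueness for
$\kappa\ge1$ and left open the case $0<\kappa<1$. DeBlassie \cite{DeB} reached
$\kappa>2(\sqrt2-1)$ and treated smooth domains, and Larsson and Pulido \cite{LP}
added tangential noise. These works, which are the closest to ours, require an
inward drift above a positive threshold.

The second is the system in the orthant
\begin{equation}\label{orth}
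dY_i=\sqrt{Y_i}\,\theta_i(Y)\cdot dB+b_i(Y)\,dt,\qquad i=1,\dots,n .
\end{equation}
For the main classes of such systems uniqueness in law is proved in
\cite{ABBP,BP,DP,EM}. A pathwise result for catalytic systems, under restrictions
on the drift, is in \cite{He}.

The third is the Wishart equation for non-negative $m\times m$ matrices
\begin{equation}\label{wish}
dX_t=\sqrt{X_t}\,dB_t+dB_t^T\sqrt{X_t}+\kappa I\,dt .
\end{equation}
Weak solutions exist for $\kappa\ge m-1$, see \cite{Bru,CFMT}. Strong solutions
are constructed in \cite{Bru,MPS} for $\kappa\ge m+1$, when the boundary is not
reached.

We prove one theorem which covers all these cases. Let $K\subset\R^n$ be compact
and let $\rho_1,\dots,\rho_k$ be $C^3$ functions, non-negative on $K$. Assume that
\begin{equation}\label{struct}
\sigma^T\nabla\rho_i=\sqrt{\rho_i}\,\theta_i,\qquad
\theta_i\ne0\ \text{ on }K\cap\{\rho_i=0\},
\end{equation}
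and that $\sigma$, $b$, $\theta_i$ are Lipschitz continuous for the distance
\begin{equation}\label{dist}
|z-\tilde z|+\sum_i\big|\sqrt{\rho_i(z)}-\sqrt{\rho_i(\tilde z)}\big| .
\end{equation}
Then two solutions of \eqref{sde} in $K$, driven by the same noise and starting
at $z$ and $\tilde z$, satisfy
\begin{equation}\label{main}
\E\sup_{t\le T}|Z_t-\tilde Z_t|^\alpha\le C_{\alpha,T}\,|z-\tilde z|^\alpha,
\qquad 0<\alpha<1 .
\end{equation}
Nothing is assumed on the size or direction of the drift, or on the angles
between the faces $\{\rho_i=0\}$. Under the same hypotheses we prove a comparison
principle and H\"older estimates for Bellman--Isaacs equations.

Pathwise uniqueness follows for \eqref{ball} with every $\kappa\ge0$, for
\eqref{orth} with fully coupled coefficients, and for \eqref{wish} with
$\kappa\ge m-1$ and initial rank at least $m-1$. As far as we know, all three
statements were open. For \eqref{sing} we obtain a unique strong solution and a
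unique Feller semigroup in the whole range of \cite{MNS}, with $c$ allowed to
change sign and $A$ to degenerate. For $c=0$ this is the known theory of
reflecting diffusions \cite{LS,DI}. We do not identify the domain of the generator
in $L^p$, and we do not treat \eqref{wish} from initial matrices of lower rank.

The proof has three ingredients. Let $y,\tilde y$ be the values of a boundary
function at two points whose distance is at most $\eps$. First, we regularize
$|y-\tilde y|$ by the homogeneous function
\[
\Phi=\big((y-\tilde y)^2+\mu^2(y+\tilde y)^2\big)^{1/2},\qquad \mu\simeq\eps .
\]
Homogeneity produces a cancellation in the It\^o term of $\Phi$, which turns out
to be of order $\eps$, up to an error
$(\sqrt y-\sqrt{\tilde y})^2/\mu$. Second, the remaining coordinates produce
errors of the same kind, and all of them are absorbed by \emph{subtracting} a
multiple of $(y-\tilde y)^2/\eps$. Third, we do not look for a Gronwall
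inequality. We show that the distance of two solutions has a small probability of
growing quickly from one scale to the next, and we use that solutions starting
together must cross infinitely many scales to separate. The idea of adding
$\sqrt\rho$ to the distance goes back to \cite{Sw}, and we use the smoothing
functions of \cite{YW} at the vertex of $\Phi$.

Section 2 lists the known results we rely on, and Section 3 fixes the class of
operators. Section 4 contains the estimates in the boundary variables, from which
the barriers of Section 5 are built. The main theorems are proved in Section 6 and
applied to \eqref{ball}, \eqref{orth}, \eqref{wish} in Section 7. Section 8 is
devoted to \eqref{sing}.

\bigskip
\noindent\textbf{Notation.} Matrices carry the Hilbert--Schmidt norm. Given two
points $z,\tilde z$ and a function $f$, we write $f$ for $f(z)$, $\tilde f$ for
$f(\tilde z)$, and
\[
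[f]=f-\tilde f,\qquad r=|z-\tilde z|,\qquad
\omega=\Big(\sum_{i=1}^k[\sqrt{\rho_i}]^2\Big)^{1/2}.
\]
Filtrations satisfy the usual conditions, and solutions of stochastic equations
are continuous and adapted.

\section{Stochastic equations and viscosity solutions}

For continuous $\sigma:D\to\R^{n\times n'}$ and $b:D\to\R^n$ on a closed set
$D\subset\R^n$ we put
\[
L=\tfrac12\tr(\sigma\sigma^TD^2)+b\cdot\nabla .
\]
The following facts can be found in \cite[Sections 5.3, 5.4]{KS} and
\cite[Chapters 4, 5]{EK}.

\begin{prop}\label{standard}
\begin{itemize}
\item[(i)] If $D=\R^n$ and $\sigma,b$ are bounded, then \eqref{sde} has a weak
solution from every point.
\item[(ii)] Weak existence and pathwise uniqueness from a given point imply
strong existence and uniqueness in law from that point.
\item[(iii)] The continuous solutions of the martingale problem for $L$ are the
laws of the weak solutions of \eqref{sde}. If there is exactly one for each
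initial distribution, then they are Markov.
\end{itemize}
\end{prop}

We also use the Crandall--Ishii lemma \cite[Theorem 3.2]{CIL}. The symbols
$\overline J^{2,\pm}_K$ denote the closures of the second order semijets relative
to $K$.

\begin{prop}\label{CI}
Let $K\subset\R^n$ be compact and let $u,-w:K\to\R$ be upper semicontinuous.
Assume that $u(z)-w(\tilde z)-\varphi(z,\tilde z)$ has a local maximum, relative
to $K\times K$, at a point near which $\varphi$ is $C^2$. Then for every $\tau>0$
there are symmetric matrices $X,\tilde X$ such that, at this point,
\[
(\nabla_z\varphi,X)\in\overline J^{2,+}_Ku(z),\qquad
(-\nabla_{\tilde z}\varphi,\tilde X)\in\overline J^{2,-}_Kw(\tilde z),
\]
\[
\begin{pmatrix}X&0\\0&-\tilde X\end{pmatrix}\le D^2\varphi+\tau(D^2\varphi)^2 .
\]
\end{prop}

\section{The operators $L$ and $\LL$}

Fix a compact set $K\subset\R^n$, functions $\rho_1,\dots,\rho_k\in C^3(\R^n)$
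which are non-negative on $K$, and $M\ge2$. Let $\ell\ge1$ be a Lipschitz constant
for all the $\rho_i$ on $K$. We say that $(\sigma,b)$ belongs to $\mathcal C_M$ if
there are $\theta_i:K\to\R^{n'}$ such that, on $K$,
\begin{itemize}
\item[(H1)] $\sigma^T\nabla\rho_i=\sqrt{\rho_i}\,\theta_i$;
\item[(H2)] $|f|\le M$ and $|[f]|\le M(r+\omega)$ for
$f=\sigma,b,\theta_1,\dots,\theta_k$;
\item[(H3)] $|\theta_i|\ge1/M$ wherever $\rho_i\le1/M$.
\end{itemize}
By compactness, the assumptions \eqref{struct}, \eqref{dist} say exactly that
$(\sigma,b)\in\mathcal C_M$ for some $M$. Lipschitz coefficients are included:
take $k=1$, $\rho_1=1$, $\theta_1=0$. Condition (H3) cannot be dropped, as the
equation $dY=\sqrt Y\,dt$ shows.

A pair of solutions driven by the same noise is governed by the operator
\[
\LL\varphi=\tfrac12\tr(\Sigma\Sigma^TD^2\varphi)+b\cdot\nabla_z\varphi
+\tilde b\cdot\nabla_{\tilde z}\varphi,\qquad
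\Sigma=\begin{pmatrix}\sigma\\ \tilde\sigma\end{pmatrix},
\]
on $K\times K$. Setting
$\Gamma\varphi=\sigma^T\nabla_z\varphi+\tilde\sigma^T\nabla_{\tilde z}\varphi$, we
have the chain rule
\begin{equation}\label{chain}
\LL\,G(\varphi_1,\dots,\varphi_p)=\sum_jD_jG\;\LL\varphi_j
+\frac12\sum_{j,j'}D_{jj'}G\;\Gamma\varphi_j\cdot\Gamma\varphi_{j'} .
\end{equation}
In particular, by (H2),
\begin{equation}\label{euclid}
\LL r^2=|[\sigma]|^2+2(z-\tilde z)\cdot[b]\le M^2\omega^2+4M^2r(r+\omega).
\end{equation}
The term $M^2\omega^2$ is the obstruction to It\^o's argument, since $\omega^2$
may be as large as $r$.

\section{The boundary variables}

We first truncate the functions $\rho_i$ at a small height $s$. Throughout
Sections 4 and 5 we assume that
\[
(\sigma,b)\in\mathcal C_M,\qquad 0<s\le s_0:=(24kM^4)^{-1},
\]
and $C_s$ denotes constants depending only on $K$, $\rho_1,\dots,\rho_k$, $M$ and
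$s$.

Fix $\psi\in C^\infty(\R)$ with $0\le\psi'\le1$, $\psi(t)=t$ for $t\le2$, and
$\psi'(t)=0$ for $t\ge3$. Put $\chi(t)=\psi'(t)\sqrt{t/\psi(t)}$, with
$\chi(0)=1$. This function is smooth, takes values in $[0,2]$, and equals $1$ for
$t\le2$ and $0$ for $t\ge3$. We define
\[
y_i=s\,\psi(\rho_i/s),\qquad \vartheta_i=\chi(\rho_i/s)\,\theta_i,\qquad
g_i=\sigma^T\nabla y_i,\qquad \beta_i=Ly_i .
\]
From (H1), (H2) and $y_i\in C^3$ we get, on $K$,
\begin{gather}
0\le y_i\le3s,\qquad |[y_i]|\le\ell r,\qquad g_i=\sqrt{y_i}\,\vartheta_i,
\qquad |\vartheta_i|\le2M,\label{y1}\\
|[\vartheta_i]|\le2M\omega+C_sr,\qquad |\beta_i|\le C_s,\qquad
|[\beta_i]|\le C_s(r+\omega).\label{y2}
\end{gather}
It is important that the coefficient of $\omega$ in the first inequality of
\eqref{y2} does not depend on $s$.

\subsection{A lower bound for $\LL[y_i]^2$}

\begin{lem}\label{diss}
On $K\times K$ we have
\[
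\LL\sum_i[y_i]^2\ge\frac{\omega^2}{4M^2}-C_s\,r(r+\omega).
\]
\end{lem}
{\sc Proof.} If $\max(\rho_i,\tilde\rho_i)>2s$, then
$|[\sqrt{\rho_i}]|\le\ell r/\sqrt{2s}$. Otherwise $g_i=\sqrt{\rho_i}\,\theta_i$ at
both points, so that
\[
[g_i]=[\sqrt{\rho_i}]\,\theta_i+\sqrt{\tilde\rho_i}\,[\theta_i].
\]
Since $2s\le1/M$, (H3) and (H2) give
\[
|[\sqrt{\rho_i}]|\le M|[g_i]|+M^2\sqrt{2s}\,(r+\omega).
\]
We square and sum over $i$, using the appropriate bound for each index:
\[
\omega^2\le3M^2\sum_i|[g_i]|^2+6kM^4s\,\omega^2+C_sr^2 .
\]
As $6kM^4s\le\frac14$, it follows that
$\omega^2\le4M^2\sum_i|[g_i]|^2+C_sr^2$. Finally, by \eqref{chain}, \eqref{y1}
and \eqref{y2},
\[
\LL[y_i]^2=|[g_i]|^2+2[y_i][\beta_i]\ge|[g_i]|^2-C_s\,r(r+\omega).
\]
\qed

\subsection{A homogeneous regularization of $|[y_i]|$}

\begin{lem}\label{homog}
For every $\mu,\delta_0>0$ there are $\Psi_i\in C^2(\R^{2n})$, independent of
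$(\sigma,b)\in\mathcal C_M$, such that on $K\times K$
\begin{gather}
|[y_i]|-\delta_0\le\Psi_i\le\ell r+6\mu s,\label{psi1}\\
\LL\Psi_i\le\frac{8M^2\omega^2}{\mu}
+C_s\Big(\mu+r+\omega+\frac{r^2}{\mu}\Big).\label{psi2}
\end{gather}
The constant $C_s$ does not depend on $\mu$ or $\delta_0$.
\end{lem}
{\sc Proof.} We drop the index $i$ and put
\[
S=y+\tilde y,\qquad U=([y],\mu S)\in\R^2,\qquad \Phi=|U| .
\]
Consider a point of $K\times K$ where $\Phi>0$, that is, where $S>0$. The Hessian
of the Euclidean norm of $\R^2$ at $U$ is the quadratic form
$W\mapsto\det(U,W)^2/|U|^3$. Moreover $\Gamma[y]=[g]$, $\Gamma S=g+\tilde g$, and
\[
S[g]-[y](g+\tilde g)=2(\tilde yg-y\tilde g).
\]
Hence \eqref{chain} gives
\begin{equation}\label{LPhi}
\LL\Phi\le|[\beta]|+\mu|\beta+\tilde\beta|
+\frac{2\mu^2|\tilde yg-y\tilde g|^2}{\Phi^3}.
\end{equation}
Since $g=\sqrt y\,\vartheta$, we can write
\[
\tilde yg-y\tilde g=\sqrt{y\tilde y}\,
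\big(\sqrt y\,[\vartheta]-[\sqrt y]\,\vartheta\big).
\]
The inequalities $y\tilde y\le S^2/4$ and $[\sqrt y]^2\le[y]^2/S$ then imply
\[
2|\tilde yg-y\tilde g|^2\le S^3|[\vartheta]|^2+S[y]^2|\vartheta|^2 .
\]
Both $\mu S$ and $|[y]|$ are at most $\Phi$. Therefore the last term of
\eqref{LPhi} is at most
\[
\frac{|[\vartheta]|^2}{\mu}+\mu|\vartheta|^2 .
\]
By \eqref{y1} and \eqref{y2}, $\LL\Phi$ is bounded by the right hand side of
\eqref{psi2}.

It remains to smooth $\Phi$ where it vanishes. Let $0<\delta\le\delta_0$. Since
$1/t$ is not integrable at $0$, there is $\phi\in C^2([0,\infty))$, vanishing near
$0$, with
\[
0\le\phi'\le1,\qquad 0\le\phi''(t)\le\delta/t,\qquad t-\delta\le\phi(t)\le t .
\]
The function $\Psi=\phi(\Phi)$ is $C^2$ on $\R^{2n}$ and satisfies \eqref{psi1},
because $|[y]|\le\Phi\le|[y]|+\mu S$. It vanishes in a neighbourhood of
$\{\Phi=0\}$. Where $\Phi>0$ we have
$\LL\Psi=\phi'(\Phi)\LL\Phi+\frac12\phi''(\Phi)|\Gamma\Phi|^2$ and
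\[
|\Gamma\Phi|^2\le|[g]|^2+\mu^2|g+\tilde g|^2\le8M^2(1+\mu^2)S
\le8M^2(1+\mu^2)\frac{\Phi}{\mu}.
\]
Thus the term containing $\phi''$ is at most $4M^2\delta(1+\mu^2)/\mu$. We choose
$\delta$ so small that this does not exceed $\mu$, and \eqref{psi2} follows.
\qed

\section{Barriers}

We now combine the two lemmas into one function for each scale $\eps$.

\begin{prop}\label{barrier}
There is $C_0$, depending only on $k,\ell,M$, with the following property. For
every $\eta\in(0,1)$ there are $C_\eta>0$ and functions
$F_\eps\in C^2(\R^{2n})$, $\eps>0$, such that
\begin{equation}\label{F}
\eta+\frac{r^2}{\eps^2}\le F_\eps\le3\eta+C_0\frac r\eps,\qquad
\LL F_\eps\le C_\eta
\end{equation}
at all points of $K\times K$ where $r\le\eps$, for all $\eps>0$ and all
$(\sigma,b)\in\mathcal C_M$.
\end{prop}
{\sc Proof.} We choose the constants in the following order:
\[
a=4M^2(M^2+2),\qquad \Lambda=8kM^2a\ell,\qquad
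s=\min\Big\{s_0,\frac{\eta}{6ka\ell\Lambda}\Big\}.
\]
Given $\eps$, let $\Psi_i$ be the functions of Lemma \ref{homog} with
$\mu=\Lambda\eps$ and $\delta_0=\eta\eps/(ka\ell)$, and define
\[
F_\eps=2\eta+\frac{r^2}{\eps^2}
+a\sum_{i=1}^k\Big(\frac{\ell\,\Psi_i}{\eps}-\frac{[y_i]^2}{\eps^2}\Big).
\]
Let $r\le\eps$. Then $|[y_i]|\le\ell\eps$, so by \eqref{psi1} each term of the sum
is at least $-\ell\delta_0/\eps$. This gives the lower bound in \eqref{F}. Again
by \eqref{psi1},
\[
F_\eps\le2\eta+\frac r\eps+ka\ell\Big(\frac{\ell r}{\eps}+6\Lambda s\Big)
\le3\eta+(1+ka\ell^2)\frac r\eps ,
\]
which is the upper bound. Finally \eqref{euclid}, Lemma \ref{diss} and
\eqref{psi2} yield
\[
\LL F_\eps\le\Big(M^2-\frac{a}{4M^2}+\frac{8kM^2a\ell}{\Lambda}\Big)
\frac{\omega^2}{\eps^2}+C_s\Big(1+\frac\omega\eps\Big)
=-\frac{\omega^2}{\eps^2}+C_s\Big(1+\frac\omega\eps\Big).
\]
The right hand side is at most $C_\eta:=C_s+C_s^2/4$.
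\qed

\section{Pathwise uniqueness and comparison}

\subsection{The stochastic equation}

\begin{teo}\label{stability}
Let $(\sigma,b)\in\mathcal C_M$. Let $Z,\tilde Z$ solve \eqref{sde}, with the same
Brownian motion, up to a stopping time $\zeta$, and assume that they stay in $K$
up to that time. Then for every $0<\alpha<1$ and $T>0$
\[
\E\Big(\sup_{t\le T\wedge\zeta}|Z_t-\tilde Z_t|^\alpha\;\Big|\;\mathcal F_0\Big)
\le C\,|Z_0-\tilde Z_0|^\alpha ,
\]
where $C$ depends only on $\alpha,T,K,M$ and $\rho_1,\dots,\rho_k$. In particular
\eqref{main} and pathwise uniqueness hold.
\end{teo}
{\sc Proof.} Fix $\alpha<\alpha'<1$. Choose first $\Theta>1$ large, then $\eta$
small, and then $t_0>0$ small, so that
\[
3\eta+C_0\Theta^{-1}+C_\eta t_0\le\Theta^{-\alpha'} .
\]
Put $r_t=|Z_{t\wedge\zeta}-\tilde Z_{t\wedge\zeta}|$ and
$\tau_j=\inf\{t:r_t\ge\Theta^j\}$ for $j\in\Z$.

On the event $\{r_0\le\Theta^{j-1},\ \tau_{j-1}\le t_0\}$ we have
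$r_{\tau_{j-1}}=\Theta^{j-1}$. We apply It\^o's formula to $F_\eps(Z,\tilde Z)$,
with $\eps=\Theta^j$, between $\tau_{j-1}$ and $\tau_j\wedge t_0\wedge\zeta$. On
this interval $r_t\le\eps$, so \eqref{F} is available, and the stochastic integral
has a bounded integrand. The initial value of $F_\eps$ is at most
$3\eta+C_0\Theta^{-1}$. Its final value is non-negative, and is at least $1$ if
$\tau_j\le t_0$. Hence, on that event,
\[
\PP(\tau_j\le t_0\mid\mathcal F_{\tau_{j-1}})
\le3\eta+C_0\Theta^{-1}+C_\eta t_0\le\Theta^{-\alpha'} .
\]
By induction, on $\{r_0\le\Theta^i\}$ we obtain
\[
\PP(\tau_j\le t_0\mid\mathcal F_0)\le\Theta^{-\alpha'(j-i)},\qquad j\ge i,
\]
and consequently
\[
\E\Big(\sup_{t\le t_0}r_t^\alpha\;\Big|\;\mathcal F_0\Big)
\le\Theta^{i\alpha}+\sum_{j\ge i}\Theta^{(j+1)\alpha}\Theta^{-\alpha'(j-i)}
\le C\,\Theta^{i\alpha}.
\]
We take the smallest possible $i$ if $r_0>0$, and let $i\to-\infty$ if $r_0=0$.
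This proves the theorem for $T=t_0$. The general case follows by repeating the
estimate on consecutive intervals of length $t_0$.
\qed

The result can be localized. Let $\sigma,b$ be continuous on a closed set $D$. We
call a point of $D$ \emph{admissible} if it has a compact neighbourhood $K$ in $D$
on which $(\sigma,b)\in\mathcal C_M$, for some $M$ and some $\rho_1,\dots,\rho_k$.

\begin{teo}\label{local}
Two solutions of \eqref{sde} in $D$, with the same initial value and the same
Brownian motion, coincide until they reach a point which is not admissible.
\end{teo}
{\sc Proof.} The admissible points are covered by the relative interiors
$K_j^\circ$ of countably many such neighbourhoods. Let
$S=\inf\{t:Z_t\ne\tilde Z_t\}$, so that $Z_S=\tilde Z_S$ when $S<\infty$. On the
event $\{S<\infty,\ Z_S\in K_j^\circ\}$ we apply Theorem \ref{stability} from time
$S$ until one of the two solutions leaves $K_j^\circ$. They coincide for a
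positive time after $S$, hence this event is negligible.
\qed

\subsection{Bellman--Isaacs equations}

The barriers do not depend on the coefficients, and this allows us to treat
nonlinear equations. Let $L_{pq}$ be a family of operators with coefficients in
$\mathcal C_M$, and let $f_{pq}$ be uniformly bounded and equicontinuous functions
on $K$. For $\lambda>0$ we consider
\begin{equation}\label{isaacs}
\lambda u=\inf_p\sup_q\,(L_{pq}u+f_{pq})\qquad\text{in }K .
\end{equation}
An upper semicontinuous $u:K\to\R$ is a \emph{subsolution} if
$\lambda u\le\inf_p\sup_q(L_{pq}\varphi+f_{pq})$ at every point where $u-\varphi$
has a local maximum relative to $K$, for every $\varphi\in C^\infty(\R^n)$.
Supersolutions are defined symmetrically. Thus the equation is imposed up to the
boundary. Its right hand side is continuous in
$(z,\nabla\varphi,D^2\varphi)$, so the inequalities extend to the closures of the
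semijets.

\begin{teo}\label{comparison}
If $u$ is a subsolution and $w$ is a supersolution of \eqref{isaacs}, then
$u\le w$ in $K$. Moreover, for every $0<\alpha<1$ there is $\lambda_\alpha$,
independent of the $f_{pq}$, such that for $\lambda>\lambda_\alpha$ every
continuous solution satisfies
\[
|u|_{C^\alpha(K)}\le\frac{C}{\lambda-\lambda_\alpha}\,
\sup_{p,q}|f_{pq}|_{C^\alpha(K)},
\]
where $|\cdot|_{C^\alpha(K)}$ is the H\"older seminorm.
\end{teo}
{\sc Proof.} Fix $\alpha$, choose $\Theta>1$ and $\eta$ with
$\Theta^\alpha(3\eta+C_0\Theta^{-1})<1$, and put $\lambda_\alpha=C_\eta/\eta$. For
$h>0$ define on $K\times K$
\[
V_h=\min\big\{\eps^\alpha F_\eps:\ \eps=\Theta^j,\ j\in\Z,\ \eps\ge\max(r,h)\big\}.
\]
By \eqref{F},
\[
\eta\max(r,h)^\alpha\le V_h\le C\max(r,h)^\alpha
\]
with $C$ independent of $h$. Only finitely many $\eps$ compete in the minimum, and
therefore $V_h$ is lower semicontinuous.

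At any point, a minimizing $\eps$ satisfies $\eps>r$. Indeed, if $\eps=r$, then
\[
(\Theta\eps)^\alpha F_{\Theta\eps}
\le\eps^\alpha\Theta^\alpha(3\eta+C_0\Theta^{-1})
<\eps^\alpha\le\eps^\alpha F_\eps .
\]
Hence $\varphi=\eps^\alpha F_\eps$ equals $V_h$ at the point and lies above $V_h$
nearby. By \eqref{F} it satisfies $\LL_{pq}\varphi\le\lambda_\alpha\varphi$ at the
point, for all $p,q$. For $0<\nu\le1$, concavity and \eqref{chain} give
$\LL_{pq}\varphi^\nu\le\nu\lambda_\alpha\varphi^\nu$ there.

Take $\nu\in(0,1]$ with $\nu\lambda_\alpha<\lambda$, and let $\delta,P\ge0$ be
such that $|[f_{pq}]|\le\delta+Pr^{\alpha\nu}$ for all $p,q$. With
$Q=P\eta^{-\nu}/(\lambda-\nu\lambda_\alpha)$ we have
\[
|[f_{pq}]|\le\delta+(\lambda-\nu\lambda_\alpha)\,QV_h^\nu .
\]
The function $u(z)-w(\tilde z)-QV_h^\nu$ attains its maximum on $K\times K$. Let
$\varphi$ be as above at a maximum point. Then $u(z)-w(\tilde z)-Q\varphi^\nu$ has
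a local maximum at the same point. We apply Proposition \ref{CI}, test the matrix
inequality on the columns of $\Sigma_{pq}$, subtract the two viscosity
inequalities, and let $\tau\to0$. This gives
\[
\lambda\big(u(z)-w(\tilde z)\big)
\le\sup_{p,q}\big(Q\,\LL_{pq}\varphi^\nu+[f_{pq}]\big)
\le\delta+\lambda QV_h^\nu .
\]
So the maximum is at most $\delta/\lambda$. Letting $h\to0$ we obtain
\[
u(z)-w(\tilde z)\le\frac\delta\lambda+CQ\,r^{\alpha\nu}\qquad\text{on }K\times K .
\]
By equicontinuity $\delta$ can be taken arbitrarily small, and $z=\tilde z$ gives
$u\le w$. The H\"older estimate is the case $u=w$, $\nu=1$, $\delta=0$.
\qed

\section{The ball, the orthant and the cone of non-negative matrices}

\subsection{Smooth domains}

\begin{teo}\label{smooth}
Let $\rho\in C^3(\R^n)$ and assume that $K=\{\rho\ge0\}$ is compact. Let
$\sigma_0,\sigma_1,b$ be Lipschitz on $K$, with $\sigma_0^T\nabla\rho=0$ on $K$
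and $\sigma_1^T\nabla\rho\ne0$ on $\{\rho=0\}$. Then \eqref{main} holds for the
solutions in $K$ of
\[
dZ=\big(\sigma_0(Z)+\sqrt{\rho(Z)}\,\sigma_1(Z)\big)\,dB+b(Z)\,dt .
\]
In particular \eqref{ball} has a unique strong solution for every $\kappa\ge0$, in
every dimension and from every point of the closed ball.
\end{teo}
{\sc Proof.} Theorem \ref{stability} applies with $k=1$ and
$\theta=\sigma_1^T\nabla\rho$. For \eqref{ball} take $\rho=1-|z|^2$, $\sigma_0=0$
and $\sigma_1=\sqrt2\,I$. Weak solutions exist for $\kappa\ge0$, see \cite{Sw},
and Proposition \ref{standard}(ii) concludes the proof.
\qed

\subsection{The orthant}

The next lemma, a version of McKean's argument, shows that certain points which
are not admissible are never reached.

\begin{lem}\label{polar}
Let $U$ be bounded and relatively open in $D$, and let $\rho\in C^2(\R^n)$ satisfy
\[
\rho\ge0,\qquad L\rho>0,\qquad
\rho L\rho-\tfrac12|\sigma^T\nabla\rho|^2\ge-C\rho^2\qquad\text{in }U .
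\]
Then, almost surely, a solution of \eqref{sde} does not visit $U\cap\{\rho=0\}$ at
a positive time.
\end{lem}
{\sc Proof.} Let $q$ be a rational time, and consider the event that $Z_q\in U$
and $\rho(Z_q)>0$. As long as $Z$ stays in $U\cap\{\rho>0\}$, the process
$\log\rho(Z)$ is the sum of a continuous local martingale and of a drift bounded
below by $-C$. Since $\rho$ is bounded, the local martingale is bounded above on
bounded time intervals. Being a time changed Brownian motion, it is then also
bounded below. Thus $\rho(Z)$ does not vanish after $q$ before $Z$ leaves $U$.

If $t>0$ and $Z_t\in U$, then $Z$ stays in $U$ on an interval ending at $t$. Since
$L\rho>0$, the semimartingale $\rho(Z)$ is not identically zero on this interval.
We choose there a rational $q$ with $\rho(Z_q)>0$ and obtain $\rho(Z_t)>0$.
\qed

\begin{teo}\label{orthant}
Let $\theta_i$ and $b_i$ be locally Lipschitz functions of
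$(\sqrt{y_1},\dots,\sqrt{y_n})$ on $D=[0,\infty)^n$.
\begin{itemize}
\item[(i)] If $\theta_i\ne0$ on $\{y_i=0\}$ for every $i$, then pathwise
uniqueness holds for \eqref{orth} from every point of $D$.
\item[(ii)] If $b_i>0$ on $\{y_i=0\}$ for every $i$, then pathwise uniqueness
holds from every point outside $N=\bigcup_i\{y_i=0,\ \theta_i=0\}$, in particular
from every interior point.
\end{itemize}
\end{teo}
{\sc Proof.} The set $N$ is closed. Taking $\rho_i=y_i$ we see that every point of
$D\setminus N$ is admissible. In case (i) $N$ is empty, and Theorem \ref{local}
applies. In case (ii), near a point where $y_i=0$ and $\theta_i=0$ we have
$b_i>\frac12|\theta_i|^2$, so Lemma \ref{polar} holds with $\rho=y_i$. Countably
many such neighbourhoods cover $N$. Hence $N$ is not reached, and Theorem
\ref{local} applies again.
\qed

\begin{os}{\rm
Case (i) contains the super-Markov chains of \cite{ABBP,BP}, where
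$\theta_i=\sqrt{2\gamma_i}\,e_i$, when $\gamma_i>0$ and $b_i$ are locally
Lipschitz. Case (ii) contains the catalytic networks of \cite{DP}, where
$\theta_i$ has factors $\sqrt{y_j}$. Theorem \ref{stability} also applies to the
Wright--Fisher system
\[
dY_i=\sum_{j\ne i}\sqrt{Y_iY_j}\,dB_{ij}+b_i(Y)\,dt,\qquad B_{ji}=-B_{ij},
\]
on the simplex, with Lipschitz $b$, because $|\theta_i|^2=1-y_i$ there.}
\end{os}

\subsection{Wishart processes}

\begin{teo}\label{wishart}
Let $m\ge2$ and $\kappa\ge m-1$. Then \eqref{wish} has a unique strong solution
from every non-negative symmetric matrix of rank at least $m-1$.
\end{teo}
{\sc Proof.} A weak solution exists by \cite{CFMT}, so we only need pathwise
uniqueness. Let $D$ be the cone of non-negative symmetric matrices. Positive
definite matrices are admissible, since the square root is smooth near them.

Let $X_*\in D$ have a kernel of dimension $j\ge1$. Denote by
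$\lambda_1\le\dots\le\lambda_m$ the eigenvalues of $X$. The function
$\rho(X)=\lambda_1+\dots+\lambda_j$ is smooth near $X_*$, and we extend it
smoothly to all symmetric matrices.

If $j=1$, then near $X_*$ in $D$ we have $\sqrt X=\sqrt\rho\,\Pi(X)+R(X)$. Here
$\Pi$ is the spectral projection of $\lambda_1$, and both $\Pi$ and $R$ are
smooth. The martingale part of $d\rho(X)$ is $2\sqrt\rho\,\tr(\Pi\,dB)$. Hence
(H1)--(H3) hold with $\theta=2\Pi$, and $X_*$ is admissible.

Let $j\ge2$. In an orthonormal basis of eigenvectors of $X$, second order
perturbation theory gives
\[
\rho(X+W)=\rho(X)+\sum_{i\le j}W_{ii}
+\sum_{i\le j<i'}\frac{W_{ii'}^2}{\lambda_i-\lambda_{i'}}+O(|W|^3).
\]
In that basis the entries of the noise in \eqref{wish} have quadratic variation
$(\lambda_i+\lambda_{i'})\,dt$ off the diagonal. The diagonal entries are
uncorrelated and have quadratic variation $4\lambda_i\,dt$. Therefore, near $X_*$
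in $D$, we have $|\sigma^T\nabla\rho|^2=4\rho$ and
\[
L\rho=j\kappa+\sum_{i\le j<i'}\frac{\lambda_i+\lambda_{i'}}{\lambda_i-\lambda_{i'}}
=j(\kappa-m+j)+O(\rho)\ge2-C\rho .
\]
Lemma \ref{polar} applies in a neighbourhood of $X_*$. A matrix of rank $m-j$ in
this neighbourhood satisfies $\rho=0$. By a countable covering for each $j\ge2$,
no matrix of rank at most $m-2$ is reached. The result now follows from Theorem
\ref{local} and Proposition \ref{standard}(ii).
\qed

\section{Singular operators and oblique derivative}

We return to \eqref{sing}. Let $\Omega\subset\R^n$ be a bounded $C^\infty$ domain.
Let $d\in C^\infty(\R^n)$ be positive in $\Omega$ and equal to the signed distance
near $\partial\Omega$, and let $v$ be a smooth vector field with
$v\cdot\nabla d=1$ near $\partial\Omega$. We assume that
$A=\frac12\sigma\sigma^T$, that $\sigma,c,b$ are Lipschitz on $\overline\Omega$,
and that
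\begin{equation}\label{range}
\gamma:=A\nabla d\cdot\nabla d>0,\qquad \frac c\gamma>-1
\qquad\text{on }\partial\Omega .
\end{equation}
The second inequality is the range of \cite[Section 8]{MNS}. Every operator
$\tr(AD^2)+d^{-1}\mathbf b\cdot\nabla$, with $A$ Lipschitz and uniformly elliptic
and $\mathbf b$ smooth and transversal, can be written in the form \eqref{sing},
with $c=\mathbf b\cdot\nabla d$ on $\partial\Omega$. We put
\[
\mathcal D_v=\{u\in C^\infty(\overline\Omega):\ v\cdot\nabla u=0
\text{ on }\partial\Omega\}
\]
and note that $\mathcal Lu$ is Lipschitz on $\overline\Omega$ for
$u\in\mathcal D_v$.

When $c<0$ the singular drift need not be integrable along the paths. We therefore
call \emph{$\mathcal L$-diffusion} a continuous adapted process $Z$ in
$\overline\Omega$ such that
\begin{equation}\label{Ldiff}
du(Z_t)=\mathcal Lu(Z_t)\,dt+\nabla u(Z_t)\cdot\sigma(Z_t)\,dB_t,
\qquad u\in\mathcal D_v .
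\end{equation}

The flow of $v$ provides coordinates $(x,y)\in\partial\Omega\times[0,2y_0]$ near
the boundary, in which $y=d$ and $v=D_y$. Choose a smooth function $h$ with
$h(y)=y^2$ near $0$, $h'(y)>0$ for $y>0$, and $h(y)=y$ for $y\ge y_0$. Let $H$ be
the homeomorphism of $\overline\Omega$ given by $H(x,y)=(x,h(y))$ in these
coordinates and by the identity elsewhere. Then $f\circ H\in\mathcal D_v$ for
every smooth $f$, and
\[
\mathcal L(f\circ H)=(Lf)\circ H,
\]
where $L$ has the coefficients
\[
\sigma_H=(DH\,\sigma)\circ H^{-1},\qquad b_H=(\mathcal LH)\circ H^{-1}.
\]

\begin{lem}\label{change}
\begin{itemize}
\item[(i)] $(\sigma_H,b_H)\in\mathcal C_M$ for some $M$, with
$K=\overline\Omega$, $k=1$ and $\rho_1=d$. Moreover $Ld=2(\gamma+c)$ on
$\partial\Omega$.
\item[(ii)] $Z$ is an $\mathcal L$-diffusion if and only if $H(Z)$ solves
\eqref{sde} with the coefficients $\sigma_H,b_H$.
\end{itemize}
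\end{lem}
{\sc Proof.} Near the boundary $H^{-1}(x,y)=(x,\sqrt y)$, so $H^{-1}$ is Lipschitz
from the distance \eqref{dist} to the Euclidean one. The functions $DH\,\sigma$
and $\mathcal LH$ are Lipschitz. Condition (H1) holds with
\[
\theta\circ H=\frac{\sigma^T\nabla(d\circ H)}{\sqrt{d\circ H}} .
\]
This function is Lipschitz and equals $2\sigma^T\nabla d$ near the boundary. Hence
(H2) holds, and so does (H3), because $|\theta|^2=8\gamma$ on $\partial\Omega$.
There we also have $Ld=\mathcal L(d^2)=2\gamma+2c$. This proves (i).

One implication in (ii) follows by applying \eqref{Ldiff} to the components of
$H$. For the other, It\^o's formula gives \eqref{Ldiff} when $u=f\circ H$ with $f$
smooth. A general $u\in\mathcal D_v$ can be written near the boundary as
\[
u=u(x,0)+\tfrac12y^2D_{yy}u(x,0)+y^3w(x,y)
\]
with $w$ smooth. Let $\xi\in C_c^\infty(\R)$ be equal to $1$ near $0$. For small
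$\eps$, the function $u_\eps=u-\xi(y/\eps)y^3w$ has the form $f\circ H$ with $f$
smooth. As $\eps\to0$ we have $u_\eps\to u$ in $C^2(\overline\Omega)$ and
$y^{-1}D_y(u-u_\eps)\to0$ uniformly. Hence \eqref{Ldiff} passes to the limit.
\qed

\begin{teo}\label{final}
Assume \eqref{range}. Then the following statements hold.
\begin{itemize}
\item[(i)] For every Brownian motion $B$ and every $z\in\overline\Omega$ there is
exactly one $\mathcal L$-diffusion $Z^z$ starting at $z$, and it is adapted to the
filtration of $B$.
\item[(ii)] The operator $(\mathcal L,\mathcal D_v)$ has exactly one extension
which generates a strongly continuous semigroup of positive contractions on
$C(\overline\Omega)$. The semigroup is $P_tf(z)=\E f(Z_t^z)$.
\item[(iii)] For every $0<\alpha<1$, $P_t$ is bounded on the space of functions
which are $\alpha$-H\"older for the distance $|H(z)-H(\tilde z)|$.
\end{itemize}
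\end{teo}
{\sc Proof.} By Lemma \ref{change} we may work with $L$. To construct a weak
solution, let $\pi$ be the nearest point projection onto $\overline\Omega$,
defined in a neighbourhood of $\overline\Omega$. We extend the coefficients as
$\sigma_H\circ\pi$ and $b_H\circ\pi$, and multiply them by a cut-off function
equal to $1$ near $\overline\Omega$. Proposition \ref{standard}(i) gives a weak
solution $W$ in $\R^n$.

In a thin exterior layer we have $\nabla d=(\nabla d)\circ\pi$, so the martingale
part of $d(W)$ vanishes there. Its drift is positive there, by continuity, Lemma
\ref{change}(i) and \eqref{range}. Thus $d(W)$ increases on every time interval
spent in the layer, and $W$ cannot leave $\overline\Omega$. Statement (i) now
follows from Theorem \ref{stability} and Proposition \ref{standard}(ii), and (iii)
follows from \eqref{main}.

By (iii) and density, $P_t$ preserves $C(\overline\Omega)$. The semigroup law
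follows from Proposition \ref{standard}(iii). By \eqref{Ldiff},
\[
P_tu=u+\int_0^tP_{t'}\mathcal Lu\,dt',\qquad u\in\mathcal D_v .
\]
Since $\mathcal D_v$ is dense, the semigroup is strongly continuous and its
generator extends $(\mathcal L,\mathcal D_v)$.

Conversely, consider a semigroup as in (ii). It preserves constants, so it is the
transition semigroup of a Markov process. The image $W$ of this process under $H$
solves the martingale problem for $L$. Using $|\cdot-z|^2$ and $|\cdot-z|^4$ as
test functions, we get $\E_z|W_t-z|^4\le Ct^2$. By Kolmogorov's criterion $W$ has
a continuous version, which is a weak solution by Proposition
\ref{standard}(iii). Uniqueness in law shows that the semigroup is $P_t$.
\qed

\begin{os}{\rm
The map $H$ depends only on $\Omega$ and $v$. Hence Theorem \ref{comparison} gives
the comparison principle for $\lambda u=\inf_p\sup_q(\mathcal L_{pq}u+f_{pq})$,
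with test functions in $\mathcal D_v$. It is enough that the $\mathcal L_{pq}$
share the field $v$, that their coefficients are bounded in the Lipschitz norm,
and that $\gamma_{pq}$ is bounded away from zero on $\partial\Omega$.

In the same way, the substitution $Y_i=y_i^2$ and Theorem \ref{orthant}(i) give
pathwise uniqueness for $\tr(AD^2)+\sum_i\frac{c_i}{y_i}D_{y_i}$ in the orthant,
under Neumann conditions, when $\sigma$ and the $c_i$ are locally Lipschitz and
$A_{ii}>0$ on $\{y_i=0\}$.}
\end{os}

\end{document}
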